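\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,hyperref}
\usepackage[margin=1.1in]{geometry}
\setlist[enumerate,1]{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\newtheorem{alphcorollary}[alphtheorem]{Corollary}

\theoremstyle{definition}
\newtheorem*{con}{Conventions}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
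\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}

\title[Rational points, multiple fibres, and Lang--Vojta]{Rational points, multiple fibres, and the Lang--Vojta conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Campana conjectured that a smooth projective variety with a dense set of rational points is special. We prove that this conjecture over $\QQ$ implies the Lang--Vojta conjecture on integral points and the Orbifold Mordell conjecture over every number field. The proof rests on an unconditional lifting theorem: the integral points of a C-pair come from rational points on finitely many smooth projective varieties whose fibres have at least the prescribed multiplicities, once infinite multiplicities are replaced by an arbitrarily large power of two. The arithmetic input consists of Monsky's theorem on congruent numbers and the Green--Tao--Ziegler theorem on linear forms in primes.
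\end{abstract}

\maketitle
\thispagestyle{empty}
\tableofcontents

\section{Introduction}

The Lang--Vojta conjecture concerns integral points on open varieties. In this paper we deduce it from a conjecture that mentions only rational points on projective varieties, namely the non-density half of Campana's conjecture on special varieties.

\begin{alphtheorem}[{Corollary~\ref{cor:lv}}]\label{thm:A}
Suppose that every smooth projective variety over $\QQ$ with a dense set of rational points is special. Then the Lang--Vojta conjecture and the Orbifold Mordell conjecture hold over every number field.
\end{alphtheorem}

We obtain this by turning integral points into rational points on projective varieties with highly multiple fibres (Theorem~\ref{thm:C}). That construction is unconditional and occupies Sections~\ref{sec:two}--\ref{sec:lift}.

\subsection{Special varieties}

We use the description of special varieties by differential forms; see \cite[\S 2]{Ca04} and \cite[Definition~1.1]{BJL}.

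\begin{definition}\label{def:special}
Let $V$ be a smooth projective variety over a field $k$ of characteristic zero. A \emph{Bogomolov sheaf} is an invertible subsheaf $\mathcal{L}\subseteq \Omega^p_{V_{\overline{k}}}$ with $p\geq 1$ and Iitaka dimension $\kappa(\mathcal{L})\geq p$. (Equality then holds, by Bogomolov's inequality.) The variety $V$ is \emph{special} if it has no Bogomolov sheaf.
\end{definition}

For a smooth quasi-projective variety one uses logarithmic forms on an snc compactification instead. The following statement is one implication of \cite[Conjecture~9.20]{Ca04}.

\begin{conjecture}[Campana]\label{conj:campana}
Let $V$ be a smooth projective variety over a number field $K$. If $V(K)$ is dense in $V$, then $V$ is special.
\end{conjecture}

A variety of general type of positive dimension is not special, so Conjecture~\ref{conj:campana} contains the Bombieri--Lang conjecture.

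\subsection{Integral points on C-pairs}\label{sec:cpairs}

A \emph{smooth proper C-pair} $(X,\Delta)$ consists of a smooth proper variety $X$ and a $\QQ$-divisor
\[ \Delta=\sum_{i}\Bigl(1-\frac{1}{m_i}\Bigr)D_i,\qquad m_i\in\ZZ_{\geq 2}\cup\{\infty\}, \]
where the $D_i$ are distinct prime divisors whose sum has simple normal crossings. It is of \emph{general type} if $K_X+\Delta$ is big.

Suppose that $(X,\Delta)$ is defined over a number field $K$. Let $S$ be a finite set of finite places, let $\mathcal{X}$ be a smooth proper model of $X$ over $\OO_{K,S}$, and write $\mathcal{D}_i\subseteq\mathcal{X}$ for the closure of $D_i$. A point $P\in X(K)$ outside $\supp\Delta$ extends to a section of $\mathcal{X}$. We call $P$ a \emph{Campana point} if, for each $i$, every nonzero coefficient of the divisor $P^*\mathcal{D}_i$ on $\Spec\OO_{K,S}$ is at least $m_i$. For $m_i=\infty$ this means that the section avoids $\mathcal{D}_i$. The next conjecture is part of \cite[Conjecture~13.23]{Ca11}.

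\begin{conjecture}[Bombieri--Lang for C-pairs]\label{conj:pairs}
If $(X,\Delta)$ is of general type and $\dim X\geq 1$, then, for all $S$ and $\mathcal{X}$ as above, the Campana points are not dense in $X$.
\end{conjecture}

When all $m_i$ are infinite, the Campana points are the $S$-integral points of $X\setminus\supp\Delta$, and Conjecture~\ref{conj:pairs} is the \emph{Lang--Vojta conjecture} \cite{Lang,Vojta}. When $X$ is a curve, it is the \emph{Orbifold Mordell conjecture} \cite[Conjecture~4.5]{Ca05}.

\subsection{Relating the conjectures}

Conjecture~\ref{conj:pairs} follows from Vojta's conjectural height inequalities, by work of Abramovich and V\'arilly-Alvarado \cite[Corollary~3.3]{AVA}. Bartsch \cite[Theorem~D]{Bartsch} showed that it implies Conjecture~\ref{conj:campana}, and more generally that it forces every smooth variety with a potentially dense set of integral points to be special. Bartsch and Javanpeykar \cite[Corollary~F and \S 5.3]{BJ} proved that this last statement implies Conjecture~\ref{conj:pairs} in turn. Their auxiliary varieties are generically torus bundles, and their hypothesis already includes the Lang--Vojta conjecture. We show that the projective case alone is enough.

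\begin{alphtheorem}[{Theorem~\ref{thm:equivalence}}]\label{thm:B}
The following statements are equivalent.
\begin{enumerate}
\item Conjecture~\ref{conj:campana} holds for $K=\QQ$.
\item Conjecture~\ref{conj:pairs} holds over every number field.
\item Every smooth quasi-projective variety over a number field with a potentially dense set of integral points is special.
\end{enumerate}
\end{alphtheorem}

The new implication is $(i)\Rightarrow(ii)$. It uses Conjecture~\ref{conj:campana} for varieties of much larger dimension than $X$. We do not show that the Bombieri--Lang conjecture for varieties of general type suffices; Remark~\ref{rem:classical} records what is needed for Lang--Vojta.

\subsection{Lifting integral points to projective varieties}

Let $f\colon V\to X$ be a morphism from a smooth projective variety, and suppose that every component of $f^*D_i$ has multiplicity at least $m_i$. Then, for $S$ large, $f$ sends the rational points of $V$ outside $f^{-1}(\supp\Delta)$ to Campana points; see \cite[Proposition~4.3]{Ca05}, \cite[Proposition~2.1.8]{Abramovich} and \cite[\S 5.2]{BJ}. Projective fibrations of this kind are constructed in \cite{BT,Ca05,BCJW,Javanpeykar}. The arithmetic applications of these examples pass from $V$ to the base, and do not require the fibre over a Campana point to have a rational point. Our main construction goes in the opposite direction.

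\begin{alphtheorem}[{Theorem~\ref{thm:lifting}}]\label{thm:C}
Let $(X,\Delta)$, $K$, $S$ and $\mathcal{X}$ be as in Section~\ref{sec:cpairs}, and let $m$ be a power of two. There are finitely many smooth projective varieties $V_j$ over $K$, each with a dense set of $K$-points, and morphisms $f_j\colon V_j\to X$ with $f_j(V_j)\not\subseteq\supp\Delta$, such that the following hold.
\begin{enumerate}
\item Every Campana point lies in $f_j(V_j(K))$ for some $j$.
\item If $m_i<\infty$, every nonzero coefficient of $f_j^*D_i$ is at least $m_i$.
\item If $m_i=\infty$, every coefficient of $f_j^*D_i$ is divisible by $m$.
\end{enumerate}
\end{alphtheorem}

The essential case is that of the pair $(\PP^1_{\QQ},[\infty])$, where the theorem reads as follows.

\begin{alphcorollary}\label{cor:D}
For every $k\geq 1$ there are a smooth projective scheme $V$ over $\QQ$ and a morphism $f\colon V\to\PP^1$ such that $f^{-1}(\infty)$ is a divisor divisible by $2^k$ and $\ZZ\subseteq f(V(\QQ))$.
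\end{alphcorollary}

Such a morphism has no section, because a section meets each fibre in a component of multiplicity one. The rational points above the integers therefore have to be found by arithmetic means.

\subsection{Poles of even order}

To prove Corollary~\ref{cor:D}, we look for a system of equations with a parameter $x$ that is soluble over $\QQ$ for every integer $x$, but is soluble over a discretely valued field only if $x$ is integral or has a pole of order divisible by $2^k$.

For $k=1$ this idea comes from the recent work on Hilbert's tenth problem over $\QQ$. A condition forcing poles at primes to have even order is one of the main ingredients in OpenAI's manuscript \cite{OpenAI}. Bhargava and Burungale \cite{BB} obtain a criterion for square denominators from congruent number curves, using the genus-point criterion of Tian, Yuan and Zhang; see also \cite{PV}, where such parity conditions are applied to auxiliary rational functions. We need a version for valuations that are trivial on $\QQ$, and we prove it directly in Section~\ref{sec:two}. Like Bhargava and Burungale, we use congruent numbers, but we only need those with two prime factors, for which Monsky's theorem \cite{Monsky} is available. The reduction to primes uses the Green--Tao--Ziegler theorem, whose application to rational points on fibrations goes back to \cite{BMS,HSW}. No result of \cite{OpenAI,BB,PV} is used in our proofs.

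Multiplicity two is not enough for the Lang--Vojta conjecture, since bigness of $K_X+D$ only gives bigness of $K_X+(1-\frac1m)D$ for large $m$. The main new step, in Section~\ref{sec:higher}, is that the construction can be applied to its own output. If $f^*[\infty]=mB$, then the rational points of $V$ above the integers are integral with respect to $B$. Imposing the condition a second time, on local equations of $B$, raises the multiplicity from $m$ to $m^2$. No further information about elliptic curves is required.

\begin{con}
Varieties are separated, of finite type and geometrically integral. Density refers to the Zariski topology. The letter $K$ always denotes a number field.
\end{con}

\section{Valuations and multiplicities}\label{sec:valuations}

In this section we express multiplicities of fibres in terms of valuations. This allows us to work with arbitrary systems of equations and to pass to smooth projective models only when needed.

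\subsection{Valued fields}

By a \emph{valued field over $K$} we mean a field extension $F/K$ with a valuation $v\colon F\to\ZZ\cup\{\infty\}$ that vanishes on $K^\times$. We do not require $v$ to be surjective. Its valuation ring is denoted by $\OO_v$.

\begin{lemma}\label{lem:forms}
Let $F$ be a valued field over $\QQ$, let $\xi,\eta\in F$ be not both zero, and let $L_1,\ldots,L_n$ be pairwise non-proportional nonzero binary linear forms over $\QQ$. Then $v(L_i(\xi,\eta))=\min(v(\xi),v(\eta))$ for all but at most one index $i$.
\end{lemma}
\begin{proof}
Each $v(L_i(\xi,\eta))$ is at least the minimum. The inequality cannot be strict for two indices, since $\xi$ and $\eta$ are $\QQ$-linear combinations of any two of the $L_i(\xi,\eta)$.
\end{proof}

Let $X$ be a proper $K$-scheme, let $B$ be an effective Cartier divisor on $X$, and let $F$ be a valued field over $K$. A point $P\in (X\setminus B)(F)$ extends uniquely to a morphism $\Spec\OO_v\to X$. Choose an open subset containing the image of the closed point on which $B$ has an equation $g$. This open subset contains $P$, and we put
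\[ v(B,P):=v(g(P))\in\ZZ_{\geq 0}. \]
This number does not depend on the choices, is additive in $B$, and is compatible with pullback. For instance, $v([\infty],x)=\max(0,-v(x))$ for $x\in\Aff^1(F)\subseteq\PP^1(F)$.

\begin{lemma}\label{lem:models}
Let $f\colon Y\to X$ be a morphism of finite type $K$-schemes with $X$ proper. There are finitely many locally closed subvarieties $Y_j\subseteq Y$ and smooth projective compactifications $Y_j\subseteq V_j$ with the following properties.
\begin{enumerate}
\item We have $Y(K)=\bigcup_j Y_j(K)$, and $Y_j(K)$ is dense in $V_j$.
\item The restriction $f|_{Y_j}$ extends to a morphism $f_j\colon V_j\to X$.
\item Let $B$ be an effective Cartier divisor on $X$ disjoint from $f(Y)$. Every coefficient of $f_j^*B$ equals $v(B,f(y))$ for some valued field $F$ over $K$ and some $y\in Y(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We argue by noetherian induction. If $Y(K)$ is empty, there is nothing to do. Otherwise, replace $Y$ by the reduced closure of $Y(K)$ and choose a non-empty smooth connected affine open subset $Y_1$. Its $K$-points are dense, so it is geometrically integral. Take the closure of the graph of $f|_{Y_1}$ in $\overline{Y}_1\times X$, where $\overline{Y}_1$ is a projective closure of $Y_1$. Chow's lemma and resolution of singularities give a smooth projective variety $V_1$, birational to $Y_1$, on which $f$ is a morphism. After shrinking $Y_1$, we may regard it as an open subset of $V_1$. Applying the induction hypothesis to $Y\setminus Y_1$ gives $(i)$ and $(ii)$.

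For $(iii)$, let $E$ be a prime divisor on $V_j$. Take $F=K(V_j)$ and $v=\ord_E$, and let $y$ be the generic point of $Y_j$.
\end{proof}

\subsection{Tests}

An \emph{existential condition} $\Phi$ in $n$ variables is a morphism $Y\to\Aff^n_{\QQ}$ of finite type. For a field $F$ of characteristic zero, we write $\Phi(F)\subseteq F^n$ for the image of $Y(F)$. We describe such conditions by polynomial equations and inequations, finite conjunctions and disjunctions, and existential quantifiers. These correspond to locally closed subschemes, fibre products, disjoint unions and projections.

\begin{definition}\label{def:test}
Let $R$ be a subring of $K$ and let $m\geq 1$. An \emph{$m$-test for $R$} is an existential condition $\Phi$ in one variable such that
\begin{enumerate}
\item $R\subseteq\Phi(K)$, and
\item if $F$ is a valued field over $\QQ$ and $x\in\Phi(F)$ satisfies $v(x)\leq 0$, then $m$ divides $v(x)$.
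\end{enumerate}
\end{definition}

\section{Congruent numbers and double fibres}\label{sec:two}

In this section we construct a $2$-test for $\ZZ$. We begin by stating the two results that we use. A positive integer is \emph{congruent} if it is the area of a right triangle with rational sides.

\begin{theorem}[{Monsky \cite[Corollary~5.15]{Monsky}}]\label{thm:monsky}
If $p\equiv 3\pmod 8$ and $q\equiv 5\pmod 8$ are primes, then $pq$ is congruent.
\end{theorem}

The next statement is a special case of \cite[Corollary~1.9]{GT10}, which is unconditional by \cite{GT12,GTZ}.

\begin{theorem}[Green--Tao--Ziegler]\label{thm:gtz}
Let $\psi_1,\ldots,\psi_n\colon\ZZ^2\to\ZZ$ be affine-linear forms whose linear parts have positive coefficients and are pairwise non-proportional. Suppose that for each prime $\ell$ there is a point of $\ZZ^2$ at which no $\psi_i$ is divisible by $\ell$. Then there is a point of $\ZZ_{>0}^2$ at which every $\psi_i$ is a positive prime.
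\end{theorem}

\subsection{A condition on pairs}

Let $\Gamma$ be the following existential condition in two variables. A pair $(a,b)$ lies in $\Gamma(F)$ if $ab\neq 0$ and there are $r,s\in F$ and $z_1,z_2,z_3,z_4\in F^\times$ such that
\[ (r,\ s,\ r+s,\ r-s)\quad\text{is a permutation of}\quad (az_1^2,\ bz_2^2,\ z_3^2,\ z_4^2). \]
For fixed $a$, $b$ and a fixed permutation, eliminating $r$ and $s$ gives an intersection of two quadrics in $\PP^3$, which is a curve of genus one.

\begin{lemma}\label{lem:gamma-local}
Let $F$ be a valued field over $\QQ$. If $(a,b)\in\Gamma(F)$, then $v(a)$ and $v(b)$ are not both odd.
\end{lemma}
\begin{proof}
Otherwise two of the elements $r,s,r+s,r-s$ have odd valuation and two have even valuation. But three of them have the same valuation by Lemma~\ref{lem:forms}.
\end{proof}

The following proof is the classical descent for right triangles.

\begin{lemma}\label{lem:gamma-global}
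If $p\equiv 3\pmod 8$ and $q\equiv 5\pmod 8$ are primes, then $(p,q)\in\Gamma(\QQ)$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:monsky}, there is a right triangle with coprime integer sides whose area lies in $pq\,\QQ^{\times 2}$. Choose one with smallest hypotenuse. Its sides are $2rs$, $r^2-s^2$ and $r^2+s^2$ for coprime integers $r>s>0$ of opposite parity. Its area is the product of the pairwise coprime positive integers $r$, $s$, $r+s$ and $r-s$. If $p$ and $q$ divide different factors, then $(p,q)\in\Gamma(\QQ)$.

Suppose instead that one factor is $pq$ times a square. The other three are then squares prime to $p$. If $p$ divides $r$, then $r+s\equiv-(r-s)\pmod p$. If $p$ divides $r+s$, then $r\equiv -s\pmod p$. If $p$ divides $r-s$, then $r+s\equiv 2r\pmod p$. All three cases are impossible, because neither $-1$ nor $2$ is a square modulo $p$.

Hence $s\in pq\,\QQ^{\times 2}$, and $r=h^2$, $r+s=c^2$, $r-s=d^2$ for positive integers $h,c,d$, with $c>d$ odd and coprime. The coprime positive integers $\frac{c+d}{2}$ and $\frac{c-d}{2}$ are the legs of a right triangle with hypotenuse $h$ and area $\frac{c^2-d^2}{8}=\frac{s}{4}$. As $h<r^2+s^2$, this contradicts the choice of the triangle.
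\end{proof}

\subsection{From primes to all integers}

\begin{proposition}\label{prop:two}
There is a $2$-test for $\ZZ$.
\end{proposition}
\begin{proof}
Put $Q=2^3\cdot 3\cdot 5\cdot 7\cdot 11$. Given $x$, write
\[ y=1+Qx,\qquad \Lambda=\{(1,1),\ (1,y),\ (y,1)\}. \]
Let $\Phi^+(F)$ be the set of $x\in F$ for which there are $\xi,\eta\in F^\times$ with
\begin{equation}\label{eq:phi}
(\lambda\xi+c\mu\eta,\ \lambda\xi+c'\mu\eta)\in\Gamma(F)\qquad\text{for all }(\lambda,\mu)\in\Lambda,\ c\in\{1,5\},\ c'\in\{2,6\}.
\end{equation}
We claim that $\Phi(F)=\{0\}\cup\Phi^+(F)\cup(-\Phi^+(F))$ defines a $2$-test for $\ZZ$.

Let $x$ be a positive integer. Substitute $\xi=8n_1+1$ and $\eta=8n_2+2$ in the twelve expressions
\[ \lambda\xi+c\mu\eta,\qquad (\lambda,\mu)\in\Lambda,\quad c\in\{1,2,5,6\}. \]
This gives twelve affine-linear forms in $(n_1,n_2)$. Their linear parts have positive coefficients, and they are pairwise non-proportional because $y>6$ makes the twelve ratios $c$, $cy$, $c/y$ distinct. Since $y\equiv 1\pmod 8$, each form is congruent to $1+2c$ modulo $8$. In particular, its values are odd.

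Let $\ell$ be an odd prime, so that $(\xi,\eta)$ takes every value in $\mathbb{F}_\ell^2$. If $\ell\leq 11$, then $y\equiv 1\pmod\ell$, and all twelve expressions equal $1$ at $(\xi,\eta)=(1,0)$. If $\ell\geq 13$, each expression is a nonzero linear form in $(\xi,\eta)$ over $\mathbb{F}_\ell$, as one of its coefficients is $1$ or $c$. Together they vanish at no more than twelve of the $\ell+1$ points of $\PP^1(\mathbb{F}_\ell)$.

Theorem~\ref{thm:gtz} therefore gives $\xi,\eta>0$ for which all twelve values are prime. These primes are $3$ modulo $8$ for $c\in\{1,5\}$, and $5$ modulo $8$ for $c\in\{2,6\}$. By Lemma~\ref{lem:gamma-global}, condition \eqref{eq:phi} holds over $\QQ$. This proves that $\ZZ\subseteq\Phi(\QQ)$.

Now let $F$ be a valued field over $\QQ$, and let $x\in\Phi^+(F)$ satisfy $v(x)<0$. Then $v(y)=v(x)$. Choose $\xi$ and $\eta$ as in \eqref{eq:phi}, and for $(\lambda,\mu)\in\Lambda$ put
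\[ w(\lambda,\mu)=\min(v(\lambda\xi),v(\mu\eta)). \]
By Lemma~\ref{lem:forms}, there are $c\in\{1,5\}$ and $c'\in\{2,6\}$ for which both entries of the pair in \eqref{eq:phi} have valuation $w(\lambda,\mu)$. Thus $w(\lambda,\mu)$ is even by Lemma~\ref{lem:gamma-local}. If $v(\eta)\leq v(\xi)$, then $w(1,y)-w(1,1)=v(y)$. If $v(\xi)\leq v(\eta)$, then $w(y,1)-w(1,1)=v(y)$. In either case $v(x)$ is even.
\end{proof}

\section{Fibres of higher multiplicity}\label{sec:higher}

We now construct $m$-tests for all powers of two and all rings of $S$-integers (Theorem~\ref{thm:tests}).

\subsection{Applying a test to a divisor}

A local equation of a divisor need not take integral values at the points we wish to lift, so a test cannot be applied to it directly. The next lemma deals with this by means of a B\'ezout relation.

\begin{lemma}\label{lem:divisor}
Let $R$ be a principal ideal domain with fraction field $K$ which admits an $m$-test. Let $X$ be a proper $K$-scheme with an effective Cartier divisor $B$, let $f\colon Y\to X\setminus B$ be a morphism of finite type, and let $z$ be a regular function on $Y$. Then there is a morphism $Y'\to Y$ of finite type with the following properties.
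\begin{enumerate}
\item Every $y\in Y(K)$ with $z(y)\in R$ lifts to $Y'(K)$.
\item Let $F$ be a valued field over $K$, and suppose that $y\in Y(F)$ lifts to $Y'(F)$. If
\[ v(B,f(y))\leq -v(z(y)), \]
then $m$ divides $v(B,f(y))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Phi$ be an $m$-test for $R$. Cover $X$ by finitely many open subsets $X_a$ on which $B$ has an equation, and put $Y_a=f^{-1}(X_a)$. The equation pulls back to a unit $g_a$ on $Y_a$. Let $Z_a\to Y_a$ be the scheme parametrizing a point of $Y_a$, a scalar $\alpha$, and preimages of the four quantities
\begin{equation}\label{eq:four}
z^2\alpha,\qquad z^2\alpha g_a^{-1},\qquad z^2(1-\alpha),\qquad z^2(1-\alpha)g_a
\end{equation}
under the morphism defining $\Phi$. Let $Y'_a$ be the disjoint union of $Z_a$ and the reduced closed subscheme $Y\setminus Y_a$, and let $Y'$ be the fibre product of the $Y_a'$ over $Y$. Thus $y\in Y(F)$ lifts to $Y'(F)$ exactly when, for every $a$ with $y\in Y_a(F)$, there is an $\alpha\in F$ for which the elements \eqref{eq:four} lie in $\Phi(F)$.

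For $(i)$, suppose that $y\in Y_a(K)$. Write $g_a(y)=r/s$ with $r,s\in R$ coprime, and choose $r',s'\in R$ with $r'r+s's=1$. For $\alpha=r'r$, the elements \eqref{eq:four} are $z(y)^2$ times $r'r$, $r's$, $s's$ and $s'r$. They lie in $R\subseteq\Phi(K)$.

For $(ii)$, put $n=v(B,f(y))$. We may assume that $n>0$. Choose $a$ such that $X_a$ contains the image of the morphism $\Spec\OO_v\to X$ extending $f(y)$. Then $y\in Y_a(F)$ and $v(g_a(y))=n$. Let $\alpha$ be as above. One of $\alpha$ and $1-\alpha$, say $\gamma$, has valuation at most zero. The two corresponding elements in \eqref{eq:four} have valuations
\[ 2v(z(y))+v(\gamma)\qquad\text{and}\qquad 2v(z(y))+v(\gamma)\pm n. \]
Both are negative, because $v(z(y))\leq -n$. Hence both are divisible by $m$, and so is $n$.
\end{proof}

\subsection{Squaring the multiplicity}

\begin{proposition}\label{prop:square}
If there is an $m$-test for $\ZZ$, then there is an $m^2$-test for $\ZZ$.
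\end{proposition}
\begin{proof}
Let $x\colon Y\to\Aff^1_\QQ\subseteq\PP^1_\QQ$ be an $m$-test for $\ZZ$. Let $Y_j\subseteq V_j$ and $f_j\colon V_j\to\PP^1$ be given by Lemma~\ref{lem:models}. By part $(iii)$ of that lemma, every coefficient of $f_j^*[\infty]$ is divisible by $m$. Since $V_j$ is smooth, we can write
\[ f_j^*[\infty]=mB_j \]
for an effective Cartier divisor $B_j$, which is disjoint from $Y_j$. Apply Lemma~\ref{lem:divisor} to the inclusion $Y_j\to V_j\setminus B_j$ and the function $z=x$, and let $Y_j'\to Y_j$ be the resulting morphism. We claim that the composition
\[ \coprod_j Y_j'\longrightarrow Y\xrightarrow{\ x\ }\Aff^1_\QQ \]
is an $m^2$-test for $\ZZ$.

Every integer equals $x(y)$ for some $j$ and some $y\in Y_j(\QQ)$, and this point lifts to $Y_j'(\QQ)$ by Lemma~\ref{lem:divisor}$(i)$. Next, let $F$ be a valued field over $\QQ$, and let $y\in Y_j(F)$ be a point with $v(x(y))<0$ which lifts to $Y_j'(F)$. Then
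\[ -v(x(y))=v(f_j^*[\infty],y)=m\cdot v(B_j,y). \]
In particular $v(B_j,y)\leq -v(x(y))$, so $m$ divides $v(B_j,y)$ by Lemma~\ref{lem:divisor}$(ii)$. Therefore $m^2$ divides $v(x(y))$.
\end{proof}

\subsection{Rings of $S$-integers}

\begin{theorem}\label{thm:tests}
Let $S$ be a finite set of finite places of $K$ and let $m$ be a power of two. Then there is an $m$-test for $\OO_{K,S}$.
\end{theorem}
\begin{proof}
Choose $N\geq 1$ with $\OO_{K,S}\subseteq\OO_K[1/N]$. Put $n=[K:\QQ]$ and $M=2^nm$. By Propositions~\ref{prop:two} and~\ref{prop:square}, there is an $M$-test $\Phi$ for $\ZZ$.

We first construct an $M$-test for $\ZZ[1/N]$. Let $\Phi'(F)$ be the set of $x\in F$ for which there are $a,b,c,d,w\in F$ and a positive divisor $b_0$ of $N^M$ with
\[ a=xb,\qquad b=b_0w^M\neq 0,\qquad ca+db=1,\qquad a,\ c,\ da,\ db\in\Phi(F). \]
Writing $x\in\ZZ[1/N]$ as a fraction $a/b$ in lowest terms with $b>0$, we see that $\ZZ[1/N]\subseteq\Phi'(\QQ)$. Now let $F$ be a valued field over $\QQ$ and let $x\in\Phi'(F)$ satisfy $v(x)<0$. If $v(db)\leq 0$, then $v(da)=v(db)+v(x)<0$. Both valuations are divisible by $M$, and hence so is $v(x)$. If $v(db)>0$, then $v(c)+v(a)=0$. One of the two summands is at most zero, so $M$ divides $v(a)$. As $v(b)=Mv(w)$, we again find that $M$ divides $v(x)$.

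Finally, let $\Phi''(F)$ be the set of $x\in F$ that satisfy an equation
\[ x^n+a_1x^{n-1}+\cdots+a_n=0\qquad\text{with } a_1,\ldots,a_n\in\Phi'(F). \]
Characteristic polynomials show that $\OO_K[1/N]\subseteq\Phi''(K)$. Let $F$ be a valued field over $\QQ$, let $x\in\Phi''(F)$ satisfy $v(x)<0$, and put $a_0=1$. The minimum of the numbers $v(a_ix^{n-i})$ is attained for two indices $i<j$, and it is at most $v(x^n)$. Thus $v(a_i)\leq iv(x)\leq 0$ and $v(a_j)\leq jv(x)\leq 0$. It follows that
\[ (j-i)\,v(x)=v(a_j)-v(a_i) \]
is divisible by $M=2^nm$. Since $0<j-i<2^n$ and $m$ is a power of two, $m$ divides $v(x)$. So $\Phi''$ is an $m$-test for $\OO_{K,S}$.
\end{proof}

\section{Lifting Campana points}\label{sec:lift}

In this section we prove Theorem~\ref{thm:C}. We keep the notation of Section~\ref{sec:cpairs}. The first step is to lift Campana points to integral points of an affine scheme. For this we use the Campana space of Bartsch and Javanpeykar \cite[\S 3 and Theorem~E]{BJ}, made affine by the device of Jouanolou and Thomason \cite[Proposition~4.4]{Weibel}. We include the construction.

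\begin{lemma}\label{lem:affine}
Suppose that $R=\OO_{K,S}$ is a principal ideal domain. There are an affine $R$-scheme $\mathcal{U}$ of finite type, with generic fibre $U$, and a morphism $f\colon\mathcal{U}\to\mathcal{X}$ such that the following hold.
\begin{enumerate}
\item Every Campana point lifts to $\mathcal{U}(R)$.
\item If $m_i=\infty$, then $f(U)$ is disjoint from $D_i$.
\item Let $F$ be a valued field over $K$, and let $y\in U(\OO_v)$ be a point whose generic point does not map into $D_i$. Then $v(D_i,f(y))$ is zero or at least $m_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cover $\mathcal{X}$ by finitely many non-empty affine open subsets $\mathcal{X}_a$. Since $\mathcal{X}$ is regular, integral and separated, $\mathcal{X}\setminus\mathcal{X}_a$ is the support of an effective Cartier divisor $\mathcal{H}_a$. Let $\mathcal{T}\to\mathcal{X}$ be the torsor under a split torus that parametrizes trivializations of all the line bundles $\OO(\mathcal{H}_a)$ and $\OO(\mathcal{D}_i)$. Their canonical sections become regular functions $h_a$ and $\delta_i$ on $\mathcal{T}$. Define $\mathcal{U}\to\mathcal{T}$ by adjoining variables $b_a$ and $u_{i,e}$, subject to
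\begin{equation}\label{eq:U}
\sum_a b_ah_a=1,\qquad \delta_i=\prod_{e=m_i}^{2m_i-1}u_{i,e}^{\,e}\quad\text{if } m_i<\infty,\qquad \delta_i=1\quad\text{if } m_i=\infty.
\end{equation}
The morphism $f\colon\mathcal{U}\to\mathcal{X}$ is affine and of finite type. The locus where $h_a$ is invertible is $f^{-1}(\mathcal{X}_a)$, which is affine. As the $h_a$ generate the unit ideal of $\Gamma(\mathcal{U},\OO_{\mathcal{U}})$, the scheme $\mathcal{U}$ is affine.

Let $P$ be a Campana point. Line bundles on $\Spec R$ are trivial, so $P$ lifts to $\mathcal{T}(R)$. The values of the $h_a$ at this lift generate the unit ideal, since the $\mathcal{X}_a$ cover $\mathcal{X}$. For finite $m_i$, every integer at least $m_i$ is a sum of integers between $m_i$ and $2m_i-1$. By unique factorization, the equations for the $\delta_i$ in \eqref{eq:U} can thus be solved up to units of $R$. We remove these units by rescaling the trivializations of the $P^*\OO(\mathcal{D}_i)$. This proves $(i)$.

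Part $(ii)$ follows from the equation $\delta_i=1$, and implies $(iii)$ for $m_i=\infty$. For finite $m_i$ we have $v(D_i,f(y))=v(\delta_i(y))=\sum_e e\,v(u_{i,e}(y))$, where all $v(u_{i,e}(y))$ are non-negative.
\end{proof}

The next proof uses the tests of Section~\ref{sec:higher} to control the points of $U(F)$ that do not lie in $U(\OO_v)$.

\begin{theorem}\label{thm:lifting}
Let $m$ be a power of two. There are finitely many smooth projective varieties $V_j$ over $K$, each with a dense set of $K$-points, and morphisms $f_j\colon V_j\to X$ with $f_j(V_j)\not\subseteq\supp\Delta$, such that the following hold.
\begin{enumerate}
\item Every Campana point lies in $f_j(V_j(K))$ for some $j$.
\item If $m_i<\infty$, every nonzero coefficient of $f_j^*D_i$ is at least $m_i$.
\item If $m_i=\infty$, every coefficient of $f_j^*D_i$ is divisible by $m$.
\end{enumerate}
\end{theorem}
\begin{proof}
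Enlarging $S$ or $m$ only strengthens the statement. We may therefore assume that $R=\OO_{K,S}$ is a principal ideal domain and that $m\geq m_i$ whenever $m_i$ is finite. Let $\Phi$ be an $m$-test for $R$ (Theorem~\ref{thm:tests}), and let $f\colon\mathcal{U}\to\mathcal{X}$ be as in Lemma~\ref{lem:affine}. Choose a closed immersion $\mathcal{U}\subseteq\Aff^n_R$ with coordinates $z_1,\ldots,z_n$. For a valued field $F$ over $K$ and $y\in U(F)$, put
\[ \mu(y)=\max\bigl(0,-v(z_1(y)),\ldots,-v(z_n(y))\bigr). \]

Let $U^\circ\subseteq U$ be the preimage of $X\setminus\supp\Delta$. We first show that there is an integer $C\geq 1$ such that, for all $F$ and all $y\in U^\circ(F)$,
\begin{equation}\label{eq:bound}
v(D_i,f(y))\leq C\mu(y)\qquad\text{whenever } m_i=\infty.
\end{equation}
Let $\overline{U}\subseteq\PP^n\times X$ be the closure of the graph of $f|_U$. Its boundary $\overline{U}\setminus U$ is the preimage of the hyperplane at infinity $H\subseteq\PP^n$. If $m_i=\infty$, the preimage of $D_i$ lies in this boundary by Lemma~\ref{lem:affine}$(ii)$. Hence $\mathcal{I}_H^C\cdot\OO_{\overline{U}}\subseteq\mathcal{I}_{D_i}\cdot\OO_{\overline{U}}$ for some $C$ and all such $i$. Pulling this inclusion back along the extension $\Spec\OO_v\to\overline{U}$ of $y$ gives \eqref{eq:bound}.

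For each $i$ and each $1\leq l\leq n$, apply Lemma~\ref{lem:divisor} to the morphism $U^\circ\to X\setminus D_i$ and the function $z_l^C$. Let $Y\to U^\circ$ be the fibre product of the resulting schemes and of the $n$ schemes expressing the conditions $z_l\in\Phi$. By Lemmas~\ref{lem:affine}$(i)$ and~\ref{lem:divisor}$(i)$, every Campana point lifts to $Y(K)$.

Now let $F$ be a valued field over $K$, and let $y\in U^\circ(F)$ be a point that lifts to $Y(F)$. Write $d_i=v(D_i,f(y))$. We claim that
\begin{equation}\label{eq:claim}
d_i=0\ \text{ or }\ d_i\geq m_i\quad\text{if } m_i<\infty,\qquad\quad m\mid d_i\quad\text{if } m_i=\infty.
\end{equation}
If $\mu(y)=0$, then $y\in U(\OO_v)$, and the claim follows from Lemma~\ref{lem:affine}$(iii)$. Suppose that $\mu(y)>0$, and choose $l$ with $\mu(y)=-v(z_l(y))$. Since $z_l(y)\in\Phi(F)$, we have $\mu(y)\geq m$. If $d_i\leq C\mu(y)$, then $m$ divides $d_i$ by Lemma~\ref{lem:divisor}$(ii)$, and the claim holds for $i$. If $d_i>C\mu(y)$, then $m_i$ is finite by \eqref{eq:bound}, and $d_i>m\geq m_i$. This proves \eqref{eq:claim}.

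The theorem follows by applying Lemma~\ref{lem:models} to $Y\to X$.
\end{proof}

Corollary~\ref{cor:D} is the case of the pair $(\PP^1_\QQ,[\infty])$ with its standard model over $\ZZ$, where $V$ is the disjoint union of the $V_j$.

\section{Applications to Campana's conjectures}

\subsection{Nonspecial varieties over $\QQ$}

The following computation is due to Campana (compare \cite[Proposition~2.11]{Ca11}).

\begin{lemma}\label{lem:nonspecial}
Let $(X,\Delta)$ be a smooth proper C-pair of general type over an algebraically closed field of characteristic zero, with $p=\dim X\geq 1$ and all $m_i$ finite. Let $f\colon V\to X$ be a surjective morphism from a smooth projective variety such that, for each $i$, every nonzero coefficient of $f^*D_i$ is at least $m_i$. Then $V$ is not special.
\end{lemma}
\begin{proof}
The natural map $f^*\omega_X\to\Omega^p_V$ is injective. The saturation of its image is the invertible sheaf $\mathcal{L}=f^*\omega_X(Z)$, where the effective divisor $Z$ is the divisorial part of the zero locus of this map. We show that $Z\geq f^*\Delta$.

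Let $E$ be a component of $f^*\Delta$, with local equation $t$ at its generic point. Near a general point of $f(E)$, choose local coordinates $x_1,\ldots,x_p$ such that the components of $\Delta$ containing $f(E)$ are $D_i=\{x_i=0\}$ for $1\leq i\leq r$. Here $r\geq 1$. For these $i$, write $f^*x_i=u_it^{e_i}$ with $u_i$ a unit and $e_i\geq m_i$. The form
\[ f^*\Bigl(\frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_r}{x_r}\wedge dx_{r+1}\wedge\cdots\wedge dx_p\Bigr) \]
has at most a simple pole along $E$, since $f^*(dx_i/x_i)=e_i\,dt/t+du_i/u_i$. Therefore
\[ \ord_E Z\ \geq\ \sum_{i=1}^r e_i-1\ \geq\ \sum_{i=1}^r e_i\Bigl(1-\frac{1}{m_i}\Bigr)\ =\ \ord_E f^*\Delta. \]
It follows that $\kappa(\mathcal{L})\geq\kappa(f^*(K_X+\Delta))=p$, so $\mathcal{L}$ is a Bogomolov sheaf.
\end{proof}

\begin{lemma}\label{lem:weil}
Let $V$ be a smooth projective variety over $K$ with $V(K)$ dense. Then there are a smooth projective variety $W$ over $\QQ$ with $W(\QQ)$ dense and a surjective morphism $W_K\to V$.
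\end{lemma}
\begin{proof}
The Weil restriction $Z=\Res_{K/\QQ}V$ is projective, and the canonical morphism $Z_K\to V$ maps $Z(\QQ)$ onto $V(K)$. Lemma~\ref{lem:models}, applied over $\QQ$ to the identity of $Z$, gives finitely many morphisms $W_j\to Z$ from smooth projective varieties with dense sets of rational points, whose images cover $Z(\QQ)$. The images of the $W_{j,K}$ in $V$ are closed and cover the dense set $V(K)$. Hence one of them equals $V$.
\end{proof}

\subsection{The equivalence of the conjectures}

\begin{theorem}\label{thm:equivalence}
The following statements are equivalent.
\begin{enumerate}
\item Conjecture~\ref{conj:campana} holds for $K=\QQ$.
\item Conjecture~\ref{conj:pairs} holds over every number field.
\item Every smooth quasi-projective variety over a number field with a potentially dense set of integral points is special.
\end{enumerate}
\end{theorem}
\begin{proof}
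The implication $(ii)\Rightarrow(iii)$ is \cite[Theorem~D]{Bartsch}. On a projective variety all rational points are integral, so $(iii)\Rightarrow(i)$.

To prove $(i)\Rightarrow(ii)$, let $(X,\Delta)$ be a smooth proper C-pair of general type and positive dimension over $K$, and suppose that its Campana points are dense for some model. Let $\Delta_m$ be obtained from $\Delta$ by replacing every infinite multiplicity by $m$. Bigness is an open condition, so we can choose a power of two $m\geq 2$ for which $K_X+\Delta_m$ is big.

Let $f_j\colon V_j\to X$ be given by Theorem~\ref{thm:lifting}. The closed subsets $f_j(V_j)$ cover the Campana points, so some $f_j$ is surjective. By Lemma~\ref{lem:weil}, there are a smooth projective variety $W$ over $\QQ$ with $W(\QQ)$ dense and a surjective morphism $W_K\to V_j$. Let $g\colon W_{\overline{K}}\to X_{\overline{K}}$ be the induced surjection. Every coefficient of $g^*D_i$ is a linear combination, with non-negative integer weights, of the coefficients of $f_j^*D_i$. If nonzero, it is therefore at least the multiplicity of $D_i$ in $\Delta_m$. By Lemma~\ref{lem:nonspecial}, applied to $(X,\Delta_m)$, the variety $W$ is not special. This contradicts $(i)$.
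\end{proof}

\begin{corollary}\label{cor:lv}
If Conjecture~\ref{conj:campana} holds for $K=\QQ$, then the Lang--Vojta conjecture and the Orbifold Mordell conjecture hold over every number field.
\end{corollary}
\begin{proof}
Both are cases of Conjecture~\ref{conj:pairs}.
\end{proof}

\begin{remark}\label{rem:classical}
In the Lang--Vojta case, the divisors $g^*D_i$ in the proof above are divisible by $m$. The morphism $g$ thus factors through the stack obtained from $X$ by taking $m$-th roots of the $D_i$, and this stack is of general type. So the Lang--Vojta conjecture already follows from the weaker form of Conjecture~\ref{conj:campana} in which multiplicities are measured by divisibility: no smooth projective variety over $\QQ$ with a dense set of rational points dominates, over $\overline{\QQ}$, such a root stack of general type and positive dimension.
\end{remark}

We end with an elementary statement that now follows from Conjecture~\ref{conj:campana}. Silverman \cite{Silverman} derived it from the $abc$ conjecture, using the same link with the powerful part of $2^n-1$.

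\begin{example}
If Conjecture~\ref{conj:campana} holds for $K=\QQ$, then there are infinitely many primes $p$ with $2^{p-1}\not\equiv 1\pmod{p^2}$. Indeed, suppose that the set $S$ of these primes, which contains $2$, is finite. For $p\notin S$, the order of $2$ modulo $p^2$ is prime to $p$, and so equals its order modulo $p$. Thus $p\mid 2^n-1$ implies $p^2\mid 2^n-1$. The numbers $2^n$ with $n\geq 1$ are then Campana points over $\OO_{\QQ,S}$ of the general type C-pair $(\PP^1,[0]+[\infty]+\frac12[1])$, contrary to Corollary~\ref{cor:lv}.
\end{example}

\end{document}
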